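\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}

\title{\bf Quantization of dual pairs and Morita equivalences\\ in Poisson geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Bim}{\mathsf{Bim}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theorembodyfont{\rm}
\newtheorem{example}[lemma]{Example}
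\newtheorem{remark}[lemma]{Remark}
\newenvironment{proof}{{\sc Proof:}}{\hspace*{\fill}$\square$\par\medskip}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove that every symplectic dual pair $P_1\leftarrow S\rightarrow\overline{P}_2$ of Poisson submersions can be quantized. The Kontsevich star product algebras of $P_1$ and $P_2$ map to that of $S$ with commuting images, and these images are mutual commutants when the maps are surjective with connected fibres. This answers a question posed by Xu in 1996. The proof rests on a second theorem: Kontsevich quantization commutes with regular coisotropic reduction, with no cohomological hypothesis. For Morita equivalences, the quantization is essentially unique and compatible with tensor products, and it identifies the quantized realizations and the diagonal bimodules of the two sides.
\end{abstract}

\section{Introduction}

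When two subalgebras of an associative algebra are each other's commutants, their representations are closely linked. This is the mechanism behind Morita equivalence of rings and behind Howe's dual pairs \cite{Ho}. Its counterpart in Poisson geometry is Weinstein's notion \cite{We83} of a {\bf dual pair}
\begin{equation}\label{eq:dp}
P_1\stackrel{J_1}{\longleftarrow}S\stackrel{J_2}{\longrightarrow}\overline{P}_2 .
\end{equation}
Here $S$ is symplectic, the bar reverses the sign of the bracket, and $J_1,J_2$ are Poisson maps, for us always submersions, whose fibres are symplectic orthogonals of one another. Xu \cite{Xu91} based the {\bf Morita equivalence} of Poisson manifolds on such diagrams. In the work of Landsman \cite{La} and of Bursztyn and Weinstein \cite{BW}, they are the arrows of a category whose automorphism groups are the Picard groups.

One would like the analogy with algebra to be a theorem about quantization. The most literal statement is false: a Morita equivalence of star product algebras reduces at $\hbar=0$ to one of commutative algebras, and so forces the manifolds to be diffeomorphic. (This more rigid relation is analyzed in \cite{BDW,BOW}.) Xu \cite{Xu98} proposed instead the notion of a {\bf quantum dual pair}, consisting of star products on the three manifolds in \eqref{eq:dp} and homomorphisms from the outer algebras to the middle one whose images are mutual commutants. He asked whether every dual pair, or every Morita equivalence, can be quantized in this sense.

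Xu treated the pairs $\mathfrak g^*\leftarrow S\rightarrow S/G$ which admit a quantum momentum map, and such maps have since been constructed on Poisson manifolds \cite{ENST}. Karabegov \cite{Ka} showed that the left and right multiplications of a natural star product quantize a formal symplectic groupoid. To our knowledge the general question has remained open. The difficulty is that Poisson maps cannot be quantized in general. There are obstructions even between symplectic manifolds \cite{Bo}, and Kontsevich's product \cite{Ko} need not have a character at a zero of the Poisson structure \cite{Wi}.

In this paper, we answer Xu's question affirmatively, and we show that the star products can be prescribed in advance. Write $\K(P)$ for the Kontsevich quantization of $P$. Theorem \ref{thm:main} provides, for {\em every} dual pair \eqref{eq:dp}, homomorphisms
$$
\K(P_1)\longrightarrow \K(S)\longleftarrow \K(P_2)^{\mathrm{op}}
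$$
which deform $J_1^*$ and $J_2^*$ and have commuting images. The images are mutual commutants if $J_1$ and $J_2$ are surjective with connected fibres. No completeness, integrability or constant rank assumption is made.

We deduce this from Theorem \ref{thm:red}, which says that Kontsevich quantization commutes with reduction. If $C\subset M$ is coisotropic and transverse to the symplectic leaves, with reduced Poisson manifold $Q$, then $C^\infty(C)[[\hbar]]$ is a $(\K(M),\K(Q))$-bimodule. For symplectic $M$, such bimodules were obtained by Bordemann \cite{Bo}, following work on group actions \cite{Fe98,BHW}. Reduction of Poisson manifolds by group actions is studied in \cite{EKS}, and the right module structure alone is constructed in \cite{BNWW}. The relative formality theorem of Cattaneo and Felder \cite{CF} and its recent extension \cite{AM} allow singular quotients, but they use vanishing conditions on the cohomology of the conormal algebroid to remove an anomaly. We show that in the regular case a bimodule exists whatever this cohomology may be, and we identify the reduced star product.

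Our tools are Kontsevich's formality theorem, its globalization by Cattaneo, Felder and Tomassini \cite{CFT}, and \v{S}evera's quantization of families \cite{Se}. The main point is that the formal neighbourhoods in $M$ of the points of $C$ split as products, and that the variation of this splitting along $C$ is {\em hamiltonian}, with hamiltonians vanishing on $C$. Formality respects both products and hamiltonian twists. It follows that a bundle of Fock modules over $C$, like the one used for lagrangian submanifolds in \cite{NT}, has a flat connection.

In the final sections we turn to Morita equivalences. We show that quantization takes their tensor product to quantum hamiltonian reduction, we prove a quantum version of Xu's correspondence between realizations, and we find that $\K(P_1)$ and $\K(P_2)$ have equivalent tensor categories of diagonal bimodules.

\section{Star products from families of formal Poisson structures}

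All manifolds, including bimodules and groupoids, are Hausdorff and second countable. Scalars are real, and maps and actions are $\R[[\hbar]]$-linear. Star products are bidifferential, have unit $1$, and satisfy $[f,g]=\hbar\{f,g\}+O(\hbar^2)$. We write $X_f=\pi^\sharp df=\{f,\cdot\}$.

\subsection{Families and their quantization}

For a vector bundle $E\to B$, let $\cO(E)=\prod_k\mathrm{Sym}^kE^*$ be the bundle of formal functions on the fibres, and let $\W(E)=\cO(E)[[\hbar]]$. We filter $\W(E)$ by giving degree $1$ to $E^*$ and degree $2$ to $\hbar$. Smoothness is understood coefficientwise, and tensor products of these bundles are completed. All fibrewise operators below lower the filtration by a bounded amount.

The following notions are the tight families of \cite{Se}. A {\bf Poisson family} $\cP$ on $E$ consists of a fibrewise formal Poisson structure $\pi$, a connection $\nabla$ on $\cO(E)$ preserving the product and the bracket, and a form $h\in\Omega^2(B,\cO(E))$, such that
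$$\nabla^2=\{h,\cdot\},\qquad \nabla h=0 .$$
An {\bf algebra family} consists of a fibrewise star product on $\W(E)$, a connection $\nabla$ preserving it, and a form $F\in\hbar^{-1}\Omega^2(B,\W(E))$, such that
$$\nabla^2=[F,\cdot],\qquad \nabla F=0 .$$
Families can be pulled back along maps of the base. They can also be {\bf twisted}, by $H\in\Omega^1(B,\cO(E))$ and $\gamma\in\hbar^{-1}\Omega^1(B,\W(E))$ respectively:
\begin{align*}
(\nabla,h)^H&=(\nabla+\{H,\cdot\},\ h+\nabla H+\tfrac12\{H,H\}),\\
(\nabla,F)^\gamma&=(\nabla+[\gamma,\cdot],\ F+\nabla\gamma+\gamma\star\gamma).
\end{align*}
Twisting by $\gamma$ and then by $\gamma'$ is twisting by $\gamma+\gamma'$. Two families of the same kind on $E'$ and $E''$ have a {\bf product} on $E'\oplus E''$, obtained by tensoring the algebras and connections and adding the $2$-forms.

Let $\U=(\U_n)$ be Kontsevich's $L_\infty$-morphism from formal multivector fields on $\R^d$ to formal polydifferential operators. We use the following facts from \cite[Secs.~6, 7]{Ko}.
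\begin{itemize}
\item[(K1)] $\U$ is $GL(d)$-equivariant, and $\U_1$ is the Hochschild--Kostant--Rosenberg map.
\item[(K2)] For $n\geq2$, $\U_n$ vanishes if all its arguments are vector fields, or if one of them is a linear vector field.
\item[(K3)] The $m$-ary component of $\U_n$ is a sum over graphs with $n$ aerial vertices, $m$ ground vertices and $2n+m-2$ edges, each edge standing for one derivative. The weight of a graph is the integral of a product of $1$-forms, one for each edge and depending only on its endpoints. The domain is the $(2n+m-2)$-dimensional space of configurations of $n$ points in the upper half plane and $m$ points on its boundary, modulo real translations and dilations.
\end{itemize}

Given a Poisson family, trivialize $E$ locally and write $\nabla=d+\xi$, where $\xi$ is a $1$-form with values in formal vector fields. The axioms say that $\alpha=\hbar\pi+\xi\pm\hbar^{-1}h$ is a Maurer--Cartan element among forms with values in multivector fields. (The sign depends only on conventions for the Schouten bracket.) Hence $\sum_n\U_n(\alpha,\dots,\alpha)/n!$ is a Maurer--Cartan element among forms with values in polydifferential operators, that is, an algebra family. Explicitly, put
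$$\U_k^\pi(a_1,\dots,a_k)=\sum_{n\geq0}\frac{\hbar^n}{n!}\,\U_{n+k}(\pi,\dots,\pi,a_1,\dots,a_k).$$
The fibrewise product is Kontsevich's star product for $\pi$, and
\begin{equation}\label{eq:quant}
\widehat\nabla=d+\U_1^\pi(\xi),\qquad F=\hbar^{-1}\U_1^\pi(h)\pm\tfrac12\U_2^\pi(\xi,\xi).
\end{equation}
By (K1) and (K2), these data do not depend on the trivialization. We call the resulting algebra family $\widehat\cP$ the {\bf quantization} of $\cP$; it commutes with pull-back. Modulo $\hbar$, the map $\U_1^\pi$ is the identity on functions and vector fields, and $\U_2^\pi(\xi,\xi)$ vanishes.

\begin{lemma}\label{lem:prod}
The quantization of a product of Poisson families is the product of their quantizations.
\end{lemma}
\begin{proof}
Write $\alpha=\alpha'+\alpha''$. Consider a graph with $n'\geq1$ aerial vertices carrying $\alpha'$ and $n''\geq1$ carrying $\alpha''$. Its operator vanishes if an edge joins vertices of the two kinds. Otherwise its integrand is a product of forms pulled back from configuration spaces of dimensions $2n'+m-2$ and $2n''+m-2$. Since the integrand has degree $2n'+2n''+m-2$, it vanishes unless $m\geq2$. So the components with $m=0,1$, which give $F$ and $\widehat\nabla$, are additive. For $m=2$, fix the ground points at $0$ and $1$. The weight then factors by Fubini's theorem, and so does the operator. Summing over graphs gives the tensor product of the two star products.
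\end{proof}

\begin{lemma}\label{lem:twist}
Let $\cP$ be a Poisson family on $E$.
\begin{itemize}
\item[(i)] The quantization of $\cP^H$ is the twist of $\widehat\cP$ by $\hbar^{-1}\U_1^\pi(H)$.
\item[(ii)] Suppose that $h=0$. Let $\Psi$ be a fibrewise algebra automorphism of $\cO(E)$ whose linear part is the identity. Then there are a form $\gamma\in\Omega^1(B,\W(E))$ and a filtered fibrewise isomorphism $T\equiv\Psi \pmod\hbar$ which carries $\widehat\cP^{\,\gamma}$ to the quantization of $\Psi_*\cP$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider first an algebra family over $B\times\R$ with $\nabla_{\partial_t}=\partial_t$, so that the product is independent of $t$. Write $\nabla=\nabla_t+dt\,\partial_t$ and $F=F_t+dt\wedge\beta_t$. The $dt$-components of the axioms read
$$\partial_t\nabla_t=[\beta_t,\cdot],\qquad \partial_tF_t=\nabla_t\beta_t .$$
Integrating these equations gives
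\begin{equation}\label{eq:hom}
(\nabla_t,F_t)=(\nabla_0,F_0)^{\gamma_t},\qquad \gamma_t=\int_0^t\beta_s\,ds .
\end{equation}

For (i), pull $\cP$ back to $B\times\R$ and twist by $tH$. The connection form has no $dt$-component, and that of the $2$-form is $dt\wedge H$. By \eqref{eq:quant}, the quantization has $\nabla_{\partial_t}=\partial_t$ and $\beta_t=\hbar^{-1}\U_1^\pi(H)$. Now apply \eqref{eq:hom}.

For (ii), let $\Psi_t$ be the automorphism sending each $\ell\in E^*$ to $\ell+t(\Psi\ell-\ell)$. Pull $\cP$ back to $B\times\R$ and transform it by $\Psi_t$. The covariant derivative along $\R$ becomes $\partial_t+\eta_t$, where the formal vector field $\eta_t$ vanishes to second order. After quantization it is $\partial_t+\U_1^{\pi_t}(\eta_t)$. By (K3), the $\hbar^n$ term of $\U_1^{\pi_t}(\eta_t)$ contains $2n+1$ derivatives, so it raises the filtration by at least $2n+2-(2n+1)=1$. The parallel transport $T_t$ is therefore given by a convergent series of iterated integrals. It is a filtered algebra isomorphism, equal to $\Psi_t$ modulo $\hbar$. Transform the quantized family by $T_t^{-1}$, apply \eqref{eq:hom}, and put $T=T_1$. Since $h=0$, the form $\beta_t$ has no pole in $\hbar$.
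\end{proof}

\begin{example}\label{ex:weyl}(The Weyl family)

Let $V\to B$ be a vector bundle with a connection $\nabla^V$ preserving a euclidean metric. A local frame $p_i$ of $V$ and the dual frame $y^i$ generate $\cO(V\oplus V^*)$. Give this bundle the canonical bracket, with $\{p_i,y^j\}=\delta_i^j$. The induced connection has curvature $\{r,\cdot\}$, where
$$r=\sum r^i_j\,y^jp_i,\qquad r^i_j\in\Omega^2(B),\qquad \sum r^i_i=0 .$$
By the Bianchi identity, $\cV=(\nabla^V,r)$ is a Poisson family. Its quantization is the bundle $\W_V$ of Moyal--Weyl algebras, with connection $\nabla^V$ and $F=\hbar^{-1}r$. Indeed, $\xi$ is linear, so (K2) applies. Also $\U_1^\pi(r)=r$, because both edges leaving a constant $\pi$ would have to end on $r$, which gives zero by antisymmetry.
\end{example}

\subsection{The Kontsevich algebra of a Poisson manifold}

Let $\J_N$ be the bundle of infinite jets of functions on a manifold $N$. It has a canonical flat connection $\nabla^N$, whose flat sections are the Taylor expansions of functions and whose complex is exact in positive degrees. An exponential map identifies $\J_N$ with $\cO(TN)$. In fibre coordinates $v^i$, we then have $\nabla^N=-\delta+\cdots$, where $\delta=\sum dx^i\,\partial/\partial v^i$ and the remaining terms do not lower the degree in $v$. We recall Fedosov's argument \cite{Fe94} in the form that we need.

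\begin{lemma}\label{lem:fed}
Let $D$ be a flat connection on $\J_N[[\hbar]]$ which is equal modulo $\hbar$ to $\nabla^N+c$, where $c\in\Omega^1(N,\J_N)$ acts by multiplication. Then evaluation $\sigma$ at $v=0$ is a bijection from the flat sections to $C^\infty(N)[[\hbar]]$. Each coefficient of its inverse is a differential operator.
\end{lemma}
\begin{proof}
The Koszul homotopy $\kappa$ raises the degree in $v$ by one and satisfies $\delta\kappa+\kappa\delta=1-\sigma$, where $\sigma=0$ on forms of positive degree. Put $R=D+\delta$. Modulo $\hbar$, the operator $\kappa R$ raises the degree in $v$. So $1-\kappa R$ can be inverted recursively, and each coefficient of the inverse involves finitely many differentiations. A flat section $s$ satisfies $(1-\kappa R)s=\sigma s$. Conversely, if $(1-\kappa R)s=f\in C^\infty(N)[[\hbar]]$, then $\sigma s=f$ and $\kappa Ds=0$. As $D^2=0$, we get $Ds=\kappa\delta Ds=\kappa RDs$, and hence $Ds=0$.
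\end{proof}

If $P$ is a Poisson manifold, then $\J_P$, with $\nabla^P$ and $h=0$, is a Poisson family $\cP_P$. Its quantization $\W_P$ has $F=O(\hbar)$, and it can be twisted to a family $(D_P,0)$ by a form in $\hbar\,\Omega^1(P,\W_P)$. In fact, if $F=\hbar^nF_n+\cdots$, then $\nabla^PF_n=0$; writing $F_n=-\nabla^P\beta$ and twisting by $\hbar^n\beta$ removes this term. By Lemma \ref{lem:fed}, the algebra of $D_P$-flat sections is $C^\infty(P)[[\hbar]]$ with a star product. We call it the {\bf Kontsevich algebra} $\K(P)$. This is the globalization of Kontsevich's product given in \cite{CFT}.

The exponential map and the twist may be chosen arbitrarily. When we form a product $P\times P'$ in the course of a proof, we use the product of the exponential maps and the sum of the twists. By Lemma \ref{lem:prod}, pull-back then embeds $\K(P)$ and $\K(P')$ in $\K(P\times P')$ as commuting subalgebras.

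\section{Coisotropic reductions as bimodules}

Let $(M,\pi)$ and $Q$ be Poisson manifolds. A {\bf regular reduction} from $M$ to $Q$ is a closed embedded submanifold $C\subset M$ with a submersion $q:C\to Q$ such that:
\begin{itemize}
\item[(R1)] $\pi^\sharp$ maps the conormal bundle of $C$ isomorphically onto $V=\ker dq$;
\item[(R2)] $\{f,g\}|_C=q^*\{f',g'\}$ for all local functions with $f|_C=q^*f'$ and $g|_C=q^*g'$.
\end{itemize}
Thus $C$ is coisotropic and transverse to the symplectic leaves. Given (R1), the left side of (R2) does not depend on the extensions $f$ and $g$.

We first compare the Poisson families of $M$ and $Q$ over $C$. Put $\J=\J_M|_C$, let $\m\subset\J$ be the maximal ideal, and let $I\subset\J$ be the ideal of $C$. The connection $\nabla^M$, pulled back to $C$, preserves $I$ and induces $\nabla^C$ on $\J/I=\J_C$. On the subbundle $q^*\J_Q\subset\J_C$ it induces the pull-back of $\nabla^Q$. Let $\cV$ be a Weyl family for $V$. The first half of the next proof is a formal version, with parameters, of the splitting theorem of \cite{We83}.

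\begin{lemma}\label{lem:split}
There is an isomorphism of bundles of Poisson algebras
$$\Psi:q^*\J_Q\otimes\cO(V\oplus V^*)\longrightarrow\J$$
which maps the ideal $(p)$ generated by the $p_i$ onto $I$ and induces the inclusion $q^*\J_Q\subset\J_C$. It carries $(q^*\cP_Q\times\cV)^H$ to $\cP_M|_C$, for some $1$-form $H$ with values in $(p)$.
\end{lemma}
\begin{proof}
{\it Step 1: canonical coordinates.} We construct bundle maps $V\to I$ and $V^*\to\m$ for which the images $z^a$ of the $p_i$ and $y^i$ satisfy the canonical relations $\{z^a,z^b\}=\omega^{ab}$.

Let $dp_i$ be the conormal vector corresponding to $p_i$ under (R1). Define $dy^i$ by a splitting of $T^*M|_C\to V^*$. Then $\pi(dp_i,dp_j)=0$ and $\pi(dp_i,dy^j)=\delta_i^j$. Subtracting $\frac12\sum_k\pi(dy^j,dy^k)\,dp_k$ from $dy^j$, we also get $\pi(dy^i,dy^j)=0$. The $\pi$-orthogonal of the span of these covectors is a complementary subbundle. Lift $V$ to $I$, and lift $V^*$ and this complement to $\m$, by smooth bundle maps. Local frames now give formal coordinates $(x,z)$ with $I=(p)$ and
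$$\{z,x\}\subset\m,\qquad \{z^a,z^b\}-\omega^{ab}\in\m^k,$$
for $k=1$.

Suppose that this holds for some $k\geq1$, and let $\epsilon^{ab}$ be the part of degree $k$ of $\{z^a,z^b\}$. Put $\partial^a=\sum_b\omega^{ab}\partial/\partial z^b$. The coordinates dual to the $\partial^a$ are $\zeta_a=y^i$ for $z^a=p_i$, and $\zeta_a=-p_i$ for $z^a=y^i$. The Jacobi identity in degree $k-1$ says that $\sum\epsilon^{ab}d\zeta_a\wedge d\zeta_b$ is closed, with $x$ as a parameter. By the Poincar\'e lemma,
$$u^b=\sum_a\zeta_a\int_0^1t\,\epsilon^{ab}(x,tz)\,dt$$
satisfies $\partial^au^b-\partial^bu^a=\epsilon^{ab}$. Replacing $z^a$ by $z^a-u^a$ therefore increases $k$ by one. If $z^b=p_j$, then $u^b\in I$: each term has either $\zeta_a=-p_i$, or $\epsilon^{ab}$ equal to a homogeneous part of $\{p_i,p_j\}\in(p)$. The correction does not depend on the frames and has degree $k+1$. So the process converges to the required bundle maps.

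{\it Step 2: the splitting.} The derivations $\partial^a$, now defined as $\{z^a,\cdot\}$, commute and satisfy $\partial^a\zeta_b=\delta^a_b$. Let $\N\subset\J$ be their common kernel, a Poisson subalgebra. The map $f\mapsto\sum_\nu(-\zeta)^\nu\partial^\nu f/\nu!$ is an algebra projection onto $\N$, and Taylor's formula gives $\J=\N[[z]]$. Thus $\J_C=\N[[y]]$, and $\{p_i,\cdot\}$ induces $\partial/\partial y^i$ on $\J_C$. By (R1), these formal vector fields frame the tangent bundle to the fibres of $q$. So $\N$ projects isomorphically onto $q^*\J_Q\subset\J_C$, and this projection is Poisson by (R2). We have now defined $\Psi$, which we use as an identification.

{\it Step 3: the connections.} Put $\nabla=\nabla^Q+\nabla^V$. The difference $\theta=\nabla^M-\nabla$ is a $1$-form with values in Poisson derivations. Applying it to the canonical relations gives $\partial^a\theta(z^b)=\partial^b\theta(z^a)$. Hence there is a unique $1$-form $H$, vanishing at $z=0$, with $\{H,z^a\}=\theta(z^a)$. Both connections preserve $I$, so $\partial H/\partial y^i=-\theta(p_i)\in I$. It follows that $H\in I$.

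The Poisson derivation $\theta-\{H,\cdot\}$ kills the $z^a$, and so it preserves $\N$. It also maps $\N$ into $I$, because the two connections agree on $q^*\J_Q\subset\J/I$ and $\{I,\N\}\subset I$. Since $\N\cap I=0$, we conclude that $\theta=\{H,\cdot\}$. Finally, the form $r+\nabla H+\frac12\{H,H\}$ takes values in $I$. Its hamiltonian derivation is $(\nabla^M)^2=0$, so it also takes values in $\N$. It is therefore zero.
\end{proof}

\begin{theorem}\label{thm:red}
For every regular reduction, $\M=C^\infty(C)[[\hbar]]$ has a bidifferential $(\K(M),\K(Q))$-bimodule structure with
$$f\cdot e\cdot g\equiv f|_C\;e\;q^*g \pmod\hbar .$$
If $q$ is surjective with connected fibres, every $\K(M)$-linear endomorphism of $\M$ is right multiplication by a unique element of $\K(Q)$.
\end{theorem}
\begin{proof}
Use the linear part of $\Psi$ to identify $TM|_C$ with $q^*TQ\oplus V\oplus V^*$. On the bundle $q^*\W_Q\otimes\W_V$, put $\nabla'=D_Q+\nabla^V$. By Lemma \ref{lem:prod} and Example \ref{ex:weyl}, the algebra family $(\nabla',\hbar^{-1}r)$ is a twist, by a form without poles, of the quantization of $q^*\cP_Q\times\cV$. Likewise $(D_M,0)$ is such a twist of the quantization of $\cP_M$. Lemmas \ref{lem:split} and \ref{lem:twist} now give a filtered algebra isomorphism and a $1$-form,
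$$T:q^*\W_Q\otimes\W_V\to\W_M|_C,\qquad \gamma=\hbar^{-1}H+(\mbox{terms without poles}),$$
with $T\equiv\Psi\pmod\hbar$ and
\begin{equation}\label{eq:key}
T^{-1}D_MT=\nabla'+[\gamma,\cdot],\qquad \hbar^{-1}r+\nabla'\gamma+\gamma\star\gamma=0 .
\end{equation}

Let $\F=q^*\W_Q\otimes\W(V)=q^*\W_Q[[y]]$. The algebra $q^*\W_Q$ acts on $\F$ from both sides. The algebra $\W_V$ acts from the left in the symmetric ordering, with $y^i$ acting by multiplication and $p_i$ by $\hbar\,\partial/\partial y^i$. These actions respect the filtrations and are compatible with the connection $\nabla'=D_Q+\nabla^V$ on $\F$. The curvature of this connection is $\sum r^i_j\,y^j\partial/\partial y^i$. Since $\sum r^i_i=0$, this is exactly the left action of $\hbar^{-1}r$.

Locally $H=\sum H^ip_i\equiv\sum H^i\star p_i\pmod\hbar$. So $H$ maps $\F$ into $\hbar\F$, and the left action of $\gamma$ preserves $\F$. We may therefore define a connection on $\F$ by
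$$Ds=\nabla's+\gamma\cdot s .$$
By \eqref{eq:key}, $D^2=0$, and for sections $a$ of $\W_M|_C$ and $b$ of $q^*\W_Q$ we have
\begin{equation}\label{eq:leib}
D(a\cdot s\cdot b)=D_Ma\cdot s\cdot b+a\cdot Ds\cdot b+a\cdot s\cdot D_Qb,
\end{equation}
where $a$ acts through $T^{-1}$.

The map $\Psi$ identifies $q^*\J_Q[[y]]$ with $\J_C$, and hence $\F$ with $\J_C[[\hbar]]$. Modulo $\hbar$, the form $\gamma$ acts as $\sum H^i|_{p=0}\,\partial/\partial y^i+c$, where $c$ is a multiplication operator. The first term is the derivation of $\J/I$ induced by $\{H,\cdot\}$. So $D\equiv\nabla^C+c\pmod\hbar$, and Lemma \ref{lem:fed} identifies the $D$-flat sections with $\M$. By \eqref{eq:leib}, they form a bimodule over $\K(M)$ and $\K(Q)$. Modulo $\hbar$, the fibrewise actions are multiplication in $\J_C$, which gives the stated classical limit. Each coefficient of $\sigma(a\cdot s\cdot b)$ involves finitely many coefficients of $a$, $s$ and $b$, so the actions are bidifferential.

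For the last assertion, we note a consequence of the bimodule axioms. Let $f\in\K(M)$ and $g\in\K(Q)$ have classical limits with $f_0|_C=q^*g_0$. For all $k\in C^\infty(M)$,
\begin{equation}\label{eq:symbol}
f\cdot(k\cdot e)-(k\cdot e)\cdot g=k\cdot(f\cdot e-e\cdot g)+[f,k]\cdot e .
\end{equation}
So $e\mapsto\hbar^{-1}(f\cdot e-e\cdot g)$ is, modulo $\hbar$, a first order operator with symbol $X_{f_0}|_C$. Now a $\K(M)$-linear endomorphism is, modulo $\hbar$, multiplication by some $u\in C^\infty(C)$. It commutes with these operators when $g=0$, so $X_fu=0$ whenever $f|_C=0$. Hence $u=q^*g$ for a unique $g\in C^\infty(Q)$. Subtract right multiplication by $g$, divide by $\hbar$, and repeat.
\end{proof}

\begin{remark}
The injectivity in (R1) cannot be dropped. If $C=Q$ is a zero of $\pi$, all the other conditions hold, and a module structure on $\M$ is a character of $\K(M)$. Willwacher \cite{Wi} has shown that such a character need not exist.
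\end{remark}

\section{Quantization of symplectic dual pairs}

A {\bf quantization} of a Poisson (resp.\ anti-Poisson) map $J:M\to P$ is a unital homomorphism (resp.\ antihomomorphism) $\K(P)\to\K(M)$ of the form $J^*+O(\hbar)$ whose coefficients are differential operators along $J$. Two quantizations are {\bf conjugate} if they differ by conjugation with an invertible element of $\K(M)$. A {\bf quantization of a dual pair} \eqref{eq:dp} is a pair of quantizations $\Phi_i:\K(P_i)\to\K(S)$ of the maps $J_i$, with commuting images.

\subsection{Existence}

The construction does not need the middle manifold to be symplectic. It uses the fact that the graph of a Poisson map is coisotropic \cite{We88}, together with the observation of \cite{Bo} that a homomorphism can be recovered from a module on the graph.

\begin{proposition}\label{prop:exist}
Let $S$ be a Poisson manifold, $J_1:S\to P_1$ a Poisson submersion, and $J_2:S\to P_2$ an anti-Poisson map. Suppose that $df\mapsto X_{J_2^*f}$ is an isomorphism from $J_2^*T^*P_2$ onto $\ker dJ_1$. Then $J_1$ and $J_2$ have quantizations $\Phi_1$ and $\Phi_2$ with commuting images. If $J_1$ is surjective with connected fibres, then for any such pair $\Phi_1$ is an isomorphism onto the commutant of the image of $\Phi_2$.
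\end{proposition}
\begin{proof}
Let $C\cong S$ be the graph of $J_2$ in $M=S\times P_2$, and let $q=J_1$. The conormal bundle of $C$ is spanned by the differentials of the functions $J_2^*f-f$. Their hamiltonian vector fields $(X_{J_2^*f},-X_f)$ are tangent to $C$ and correspond to $X_{J_2^*f}$ on $S$. This proves (R1). Condition (R2) follows by extending functions on $C$ to be constant along $P_2$.

By Theorem \ref{thm:red}, $\M=C^\infty(S)[[\hbar]]$ has left actions of $\K(S)$ and $\K(P_2)$ and a right action of $\K(P_1)$, and the three actions commute. The map $\K(S)\to\M$, $f\mapsto f\cdot1$, is a series of differential operators beginning with the identity, so it has an inverse of the same kind. Define $\Phi_1$ and $\Phi_2$ by
$$\Phi_1(a)\cdot1=1\cdot a,\qquad \Phi_2(b)\cdot1=b\cdot1 .$$
These maps are unital and differential, and they reduce to $J_1^*$ and $J_2^*$. Moreover,
\begin{gather*}
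\Phi_1(a)\Phi_1(a')\cdot1=1\cdot(aa'),\qquad \Phi_2(b)\Phi_2(b')\cdot1=(b'b)\cdot1,\\
\Phi_1(a)\Phi_2(b)\cdot1=b\cdot1\cdot a=\Phi_2(b)\Phi_1(a)\cdot1 .
\end{gather*}
So they are commuting quantizations.

Now let $J_1$ be surjective with connected fibres. Then $\Phi_1$ is injective, since $J_1^*$ is. If $f\in\K(S)$ commutes with the image of $\Phi_2$, its classical limit is killed by every $X_{J_2^*b}$, and so has the form $J_1^*a$. Then $\hbar^{-1}(f-\Phi_1(a))$ again lies in the commutant. Repeating this step, we find that $f$ is in the image of $\Phi_1$.
\end{proof}

\begin{theorem}\label{thm:main}
Every dual pair $P_1\leftarrow S\rightarrow\overline{P}_2$ has a quantization $(\Phi_1,\Phi_2)$. If $J_1$ and $J_2$ are surjective with connected fibres, it embeds $\K(P_1)$ and $\K(P_2)^{\mathrm{op}}$ in $\K(S)$ as mutual commutants.
\end{theorem}
\begin{proof}
Since $S$ is symplectic and $J_2$ is a submersion, $df\mapsto X_{J_2^*f}$ is an isomorphism onto the symplectic orthogonal of $\ker dJ_2$, which is $\ker dJ_1$. Proposition \ref{prop:exist} gives the quantization and one of the commutants. The last paragraph of its proof, with the indices exchanged, gives the other.
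\end{proof}

\begin{example}(Symplectic groupoids and gauge transformations)

The target and source maps of a symplectic groupoid $(\Gamma,\omega)$ over $(P,\pi)$ form a dual pair. If the source fibres are connected, $\K(P)$ and $\K(P)^{\mathrm{op}}$ are thus mutual commutants in $\K(\Gamma)$. More generally, let $\tau_B\pi$ be the gauge transform of $\pi$ by a closed $2$-form $B$. Then $(\Gamma,\omega-s^*B)$ is a dual pair between $\pi$ and $\tau_B\pi$ \cite{BR,BW}, so $\K(P,\pi)$ and $\K(P,\tau_B\pi)^{\mathrm{op}}$ are mutual commutants in its Kontsevich algebra. In contrast with algebraic Morita equivalence \cite{BDW}, no integrality condition on $B$ appears.
\end{example}

\begin{example}(Momentum maps)

Let a connected Poisson--Lie group $G$ act freely and properly on a Poisson manifold $S$, with a Poisson momentum map $S\to G^*$. Proposition \ref{prop:exist}, with $P_2=\overline{G^*}$, quantizes the momentum map and identifies the commutant of its image with $\K(S/G)$.
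\end{example}

\subsection{Uniqueness}

From now on, ``simply connected'' includes ``connected''. An element $e$ of an $A$-bimodule is {\bf central} if $ae=ea$ for all $a\in A$.

\begin{lemma}\label{lem:central}
Let $A$ be a star product algebra on $P$, let $\phi:N\to P$ be a smooth map, and let $E\to N$ be a vector bundle. Suppose that $\Gamma(E)[[\hbar]]$ is an $A$-bimodule on which $f$ acts from both sides as $\phi^*f$ modulo $\hbar$. Suppose that
$$\nabla_fe=\hbar^{-1}(fe-ef)\bmod\hbar$$
satisfies $\nabla_f(ke)=k\nabla_fe+(Y_fk)e$ for $k\in C^\infty(N)$. Suppose finally that $df\mapsto Y_f$ is an isomorphism from $\phi^*T^*P$ onto $\ker d\rho$, for a surjective submersion $\rho:N\to N'$ with simply connected fibres.

Then $\nabla$ is a flat connection along the fibres of $\rho$, and its flat sections are exactly the classical limits of the central elements. If $E$ is the trivial line bundle, some central element has a nowhere vanishing classical limit.
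\end{lemma}
\begin{proof}
The bimodule axioms give $\nabla_{fg}=\phi^*f\,\nabla_g+\phi^*g\,\nabla_f$ and $[\nabla_f,\nabla_g]=\nabla_{\{f,g\}}$. So $\nabla_f$ depends only on $df$ and defines a flat connection along the fibres. Every closed $E$-valued $1$-form along the fibres is exact: integrate along paths in the fibres, starting from a local section of $\rho$, and glue by a partition of unity on $N'$.

Classical limits of central elements are clearly flat. Conversely, suppose that
$$fe-ef\equiv\hbar^nc(f)\pmod{\hbar^{n+1}}$$
for all $f$, with $n\geq2$. The same axioms show that $c$ is a derivation and that $c(\{f,g\})=\nabla_fc(g)-\nabla_gc(f)$. Thus $c$ is a closed $1$-form along the fibres, and $c=\nabla u$ for some $u$. Replacing $e$ by $e-\hbar^{n-1}u$ increases $n$, and the process converges to a central element. On the trivial line bundle, the connection form is the fibrewise differential of a function $w$, and $\exp(-w)$ is a flat section.
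\end{proof}

The next statement applies to all the generalized morphisms of Poisson manifolds considered in \cite{BW}.

\begin{proposition}\label{prop:unique}
Suppose that $J_2$ in \eqref{eq:dp} is surjective with simply connected fibres. Then any two quantizations are related by
$$\Phi_1'=u\,\Phi_1u^{-1},\qquad \Phi_2'=u\,(\Phi_2\circ\chi)\,u^{-1},$$
where $u\in\K(S)$ is invertible and $\chi$ is an automorphism of $\K(P_2)$ equal to the identity modulo $\hbar$.
\end{proposition}
\begin{proof}
Let $\K(P_1)$ act on $\K(S)$ from the left through $\Phi_1'$ and from the right through $\Phi_1$. Lemma \ref{lem:central} applies with $Y_f=X_{J_1^*f}$ and $\rho=J_2$. It gives an invertible $u$ with $\Phi_1'(a)u=u\Phi_1(a)$ for all $a$. Then $\Phi_2$ and $u^{-1}\Phi_2'u$ are anti-isomorphisms onto the same commutant, and they have the same classical limit.
\end{proof}

\section{Morita equivalence after quantization}

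A {\bf Morita bimodule} \cite{Xu91,BW} is a dual pair \eqref{eq:dp} in which $J_1$ and $J_2$ are complete and surjective, with simply connected fibres. In this section we fix a Morita bimodule and a quantization $(\Phi_1,\Phi_2)$ of it.

\subsection{Tensor products and realizations}

We recall the classical construction \cite{Xu91,La,BW}. Let $\mu:X\to P_2$ be a complete Poisson map from a Poisson manifold. The source-simply-connected symplectic groupoid $\Gamma(P_2)$ acts on $X$ (see \cite{CrFe}), and it acts principally on $S$. Put
$$C=S\times_{P_2}X,\qquad Y=S*X=C/\Gamma(P_2).$$
The fibres of the quotient map $q:C\to Y$ are copies of $J_1$-fibres. Their tangent spaces are freely spanned by the hamiltonian vector fields of the functions $J_2^*f-\mu^*f$, as $f$ runs over local coordinates on $P_2$. So $C$ is a regular reduction from $S\times X$ to $Y$. The map $J_1$ descends to a Poisson map $\nu:Y\to P_1$. For symplectic $X$, the assignment $X\mapsto S*X$ is Xu's equivalence between the complete symplectic realizations of $P_2$ and those of $P_1$.

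Now let $\Theta$ be a quantization of $\mu$. Let $\I\subset\K(S\times X)$ be the left ideal generated by the elements $\Phi_2(a)-\Theta(a)$. The quantum counterpart of $S*X$ is the {\bf quantum hamiltonian reduction}
$$\K(S)*\K(X)=\{b\in\K(S\times X)\;|\;\I b\subset\I\}/\I .$$
It receives a homomorphism from $\K(P_1)$, induced by $\Phi_1$.

\begin{theorem}\label{thm:xu}
For each $\Theta$ there is an isomorphism $\K(S)*\K(X)\cong\K(S*X)$ under which $\Phi_1$ becomes a quantization $\Lambda$ of $\nu$. These isomorphisms can be chosen so that $\Theta\mapsto\Lambda$ induces a bijection between conjugacy classes of quantizations of $X\to P_2$ and conjugacy classes of quantizations of $S*X\to P_1$.
\end{theorem}
\begin{proof}
Fix a $(\K(S\times X),\K(Y))$-bimodule $\M=C^\infty(C)[[\hbar]]$ as in Theorem \ref{thm:red}. Call $m\in\M$ a generator if its classical limit vanishes nowhere. We consider the equations
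\begin{align}
\Phi_2(a)\,m&=\Theta(a)\,m,&&a\in\K(P_2),\label{eq:one}\\
\Phi_1(a)\,m&=m\,\Lambda(a),&&a\in\K(P_1).\label{eq:two}
\end{align}

Given $\Theta$, let $\K(P_2)$ act on $\M$ from the left through $\Theta$ and from the right through the antihomomorphism $\Phi_2$. By \eqref{eq:symbol}, Lemma \ref{lem:central} applies with $\rho=q$. So \eqref{eq:one} is solved by some generator $m$. The classical limit of any other solution is flat, and hence is that of $m$ times a function on $Y$. By induction on the order in $\hbar$, every solution is $mb$ for a unique $b\in\K(Y)$. Since $\Phi_1(a)m$ is a solution, \eqref{eq:two} defines a homomorphism $\Lambda\equiv\nu^*\pmod\hbar$. Solving \eqref{eq:two} order by order along local sections of $q$ shows that $\Lambda$ is differential. Changing the generator $m$ conjugates $\Lambda$. Replacing $(\Theta,m)$ by $(u\Theta u^{-1},um)$, with $u\in\K(X)$ invertible, leaves $\Lambda$ unchanged.

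Conversely, given a quantization $\Lambda$ of $\nu$, let $\K(P_1)$ act on $\M$ from the left through $\Phi_1$ and from the right through $\Lambda$. This time Lemma \ref{lem:central} applies to the projection $\rho:C\to X$, whose fibres are $J_2$-fibres. So \eqref{eq:two} is solved by some generator $m$, and every solution is $bm$ for a unique $b\in\K(X)$. Then \eqref{eq:one} defines a quantization $\Theta$ of $\mu$. As before, its conjugacy class depends only on that of $\Lambda$. In both directions, $\Theta$ and $\Lambda$ correspond when \eqref{eq:one} and \eqref{eq:two} are solved by a common generator. So the two constructions are mutually inverse.

It remains to identify the reduction. For a common generator $m$, the map $b\mapsto bm$ from $\K(S\times X)$ to $\M$ is onto, since it is onto modulo $\hbar$. Its kernel contains $\I$. Choose an embedding $(x_1,\dots,x_l):P_2\to\R^l$, so that the functions $J_2^*x_i-\mu^*x_i$ generate the vanishing ideal of $C$. If $bm=0$, the classical limit of $b$ vanishes on $C$, and therefore
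$$b=\sum_ig_i\star(\Phi_2(x_i)-\Theta(x_i))+\hbar b',\qquad b'm=0 .$$
Iterating, we find $b\in\I$, so the kernel is $\I$. Thus $\I b\subset\I$ if and only if $bm$ solves \eqref{eq:one}, that is, if and only if $bm=m\lambda(b)$ for some $\lambda(b)\in\K(Y)$. The map $\lambda$ is a surjective homomorphism with kernel $\I$, and $\lambda\circ\Phi_1=\Lambda$.
\end{proof}

Although a complete Poisson map may have no quantization, the theorem shows that having one is a Morita invariant property. This applies to complete symplectic realizations, and also to inclusions of closed Poisson submanifolds. When $X$ is itself a Morita bimodule, we obtain the compatibility of quantization with composition, and in particular with the product in Picard groups.

\begin{corollary}\label{cor:comp}
Let $(\Theta,\Phi_3)$ be a quantization of a Morita bimodule $P_2\leftarrow X\rightarrow\overline{P}_3$. Then $\Phi_1$ and $\Phi_3$ induce, through $\K(S)*\K(X)\cong\K(S*X)$, a quantization of $P_1\leftarrow S*X\rightarrow\overline{P}_3$.
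\end{corollary}
\begin{proof}
The image of $\Phi_3$ commutes with those of $\Phi_1$, $\Phi_2$ and $\Theta$. So $\lambda\circ\Phi_3$ is defined and commutes with $\Lambda$. It is differential, with the correct classical limit, by the argument given for $\Lambda$.
\end{proof}

\subsection{Diagonal bimodules and Picard groups}

For a star product algebra $A$, call an $A$-bimodule $E$ {\bf diagonal} if it is finitely generated and projective as a left module and $ae-ea\in\hbar E$ for all $a\in A$, $e\in E$. These bimodules form a tensor category $\Bim(A)$ under $\otimes_A$. Their classical limits are vector bundles with flat contravariant connections, whose Morita invariance is studied in \cite{Gi}.

\begin{theorem}\label{thm:bim}
A quantized Morita bimodule induces an equivalence of tensor categories
$$\Bim(\K(P_1))\simeq\Bim(\K(P_2)).$$
\end{theorem}
\begin{proof}
Regard $A=\K(P_1)$ and $B=\K(P_2)^{\mathrm{op}}$ as commuting subalgebras of $R=\K(S)$. Let $\mathsf C$ be the category of finitely generated projective left $R$-modules $\E$ with commuting $R$-linear right actions of $A$ and $B$, such that $ae-ea\in\hbar\E$ for $a\in A\cup B$. There is a functor
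$$\Bim(A)\to\mathsf C,\qquad E\mapsto R\otimes_AE,$$
where $A$ acts on the right of $E$ and $B$ on the right of $R$. We claim that it is an equivalence, whose inverse takes $\E$ to the $A$-bimodule $\E^B$ of $B$-central elements.

As an $\R[[\hbar]]$-module, $\E=\Gamma(E_0)[[\hbar]]$ for a vector bundle $E_0$ over $S$. The computation \eqref{eq:symbol} shows that Lemma \ref{lem:central} applies to the $B$-bimodule $\E$, with $\rho=J_1$. Since the $J_1$-fibres are simply connected, $E_0=J_1^*W$ for a vector bundle $W$ over $P_1$ whose sections are the flat sections of $E_0$. The lemma gives $\E^B/\hbar\E^B=\Gamma(W)$, a finitely generated projective $C^\infty(P_1)$-module.

A map between $\hbar$-adically complete torsion-free modules is an isomorphism if it is one modulo $\hbar$. Lift an idempotent defining $\Gamma(W)$ to a matrix over $A$. The resulting projective module maps to $\E^B$ by an isomorphism modulo $\hbar$, so $\E^B\in\Bim(A)$. The natural maps $R\otimes_A\E^B\to\E$ and $E\to(R\otimes_AE)^B$ are also isomorphisms modulo $\hbar$. This proves the claim.

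By symmetry, $G\mapsto R\otimes_BG$ is an equivalence $\Bim(B)\to\mathsf C$. The tensor categories $\Bim(A)$ and $\Bim(B)$ act on $\mathsf C$ by $\otimes_A$ and $\otimes_B$, and these actions commute. If $E,E'$ correspond to $G,G'$, we therefore have natural isomorphisms
$$R\otimes_AE\otimes_AE'\cong(R\otimes_BG)\otimes_AE'\cong(R\otimes_AE')\otimes_BG\cong R\otimes_BG'\otimes_BG .$$
The middle one just exchanges two factors, so they are compatible with associativity and units. Finally, a $B$-bimodule is the same as a $\K(P_2)$-bimodule, and $G'\otimes_BG=G\otimes_{\K(P_2)}G'$.
\end{proof}

Let $\Pic_0(A)$ be the group of isomorphism classes of invertible objects of $\Bim(A)$. It is the kernel of the classical limit map $\Pic(A)\to\Pic(C^\infty(P))\to\mathrm{Diff}(P)$; compare \cite[Sec.~2]{BW}. Passing to invertible objects in Theorem \ref{thm:bim} gives the following.

\begin{corollary}
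If $P_1$ and $P_2$ are Morita equivalent, then $\Pic_0(\K(P_1))\cong\Pic_0(\K(P_2))$.
\end{corollary}

\section{Further questions}

\subsection{Coherence}

By Proposition \ref{prop:unique} and Corollary \ref{cor:comp}, quantization respects the composition of Morita bimodules up to automorphisms equal to the identity modulo $\hbar$. We have not shown that these automorphisms can be chosen coherently. If they can, $\Pic(P)$ acts on the tensor category $\Bim(\K(P))$, and it would be interesting to know how much of the Picard group this action detects.

\subsection{Other quantizations}

Kontsevich's theorem classifies all star products by formal Poisson structures, for which Morita equivalence is defined in \cite{BOW}. Do two star products form a quantum dual pair over a Morita bimodule exactly when their formal Poisson structures are Morita equivalent? Our results are also formal in $\hbar$. The corresponding problem for $C^*$-algebras and Hilbert bimodules \cite{La}, where integrality conditions should enter, is not addressed here.

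\end{document}
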